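# Bounded negativity fails for symplectic 4-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symplectic form on $\mathbb{CP}^2\#k\overline{\mathbb{CP}}^2$ with $k\ge10$, we construct connected embedded symplectic surfaces of arbitrarily negative self-intersection. The threshold is sharp. We settle the same question for all rational and ruled manifolds and for all smooth surfaces in $\mathbb{CP}^3$. We also prove an existence theorem for symplectic surfaces beyond the range of Seiberg–Witten theory. It determines the minimal genus of every class of nonnegative square in a rational surface whose multiplicities are at most a universal fraction of its degree. The main tool is a bound on commutator length in braid groups that is uniform in the number of strands.

## 1. Introduction

A *surface* in a 4-manifold is closed, connected, oriented and embedded. A closed symplectic 4-manifold has *bounded negativity* if the self-intersection numbers of its symplectic surfaces are bounded below. We write $K$ for the canonical class and $g(A)=1+\frac12(A^2+K\cdot A)$.

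Dorfmeister, Li and Wu [DLW] raised two general questions.

1. Does every closed symplectic 4-manifold have bounded negativity? This is the symplectic version of the bounded negativity conjecture of algebraic geometry [B+].
2. Which classes are represented by symplectic surfaces? Their Speculation 1.10 is that $A$ is so represented exactly when $\omega(A)>0$ and $A$ is represented by a smooth surface of genus $g(A)$.

**Previous results.** In [DLW], the speculation is proved for spheres of square at least $-4$ in rational manifolds, and for all spheres in irrational ruled manifolds. That paper also constructs very negative spheres, but with a growing number of blow-ups. Bounded negativity is known for $S^2$-bundles and for minimal manifolds of Kodaira dimension zero [Dor, §§2–3].

The general existence results are Donaldson's theorem on large multiples [Don] and the consequences of Taubes' theory [Ta]. For rational and ruled manifolds, B.-H. Li and T.-J. Li [LL] used the latter to treat classes with $A^2\ge K\cdot A$. For $A=dH-\sum m_iE_i$, this condition is
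$$d^2+3d\ge \sum m_i^2+\sum m_i .$$
Beyond it, the survey [DL, §3.1] records results for $k\ge10$ only in special cases, such as $m_i\le2$ for $i\ge10$, and describes reduced classes of negative square as not understood.

**New results.** We answer the first question negatively.

**Theorem A.**
1. *A rational or ruled symplectic 4-manifold has bounded negativity if and only if it is an $S^2$-bundle or is $\mathbb{CP}^2\#k\overline{\mathbb{CP}}^2$ with $k\le9$.*
2. *A smooth complex surface of degree $d$ in $\mathbb{CP}^3$, with the Fubini–Study form, has bounded negativity if and only if $d\le4$.*
3. *Every closed symplectic 4-manifold has a blow-up without bounded negativity.*

*In each case of failure there are symplectic surfaces $S_j$ with $S_j^2\to-\infty$ and genus at most a constant times $|S_j^2|$.*

Part (1) contradicts Theorem 1.1 of the preprint [Dor], which asserts bounded negativity for all rational and ruled manifolds. The reduction before Theorem 4.2 there assumes that a surface splits into closed pieces when the manifold is cut, as a fibre sum, around each blown-up point. The braid monodromy around a multiple point prevents this in general.

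Our second theorem is an analogue, for surfaces, of Biran's packing stability [Bi].

**Theorem B.** *There are universal constants $\varepsilon,c>0$ with the following property. Let $\Sigma\subset(M,\omega)$ be a symplectic surface with $\Sigma^2>0$. Let $d,m_1,\dots,m_k$ be positive integers such that*
$$m_i\le\varepsilon d,\qquad d^2\,\Sigma^2\ \ge\ \sum m_i^2-c\sum m_i .$$
*Then $d[\Sigma]-\sum m_iE_i$ is represented by a symplectic surface in a sufficiently small $k$-fold blow-up of $M$.*

Take $\Sigma$ to be a line in $\mathbb{CP}^2$. By the symplectic Thom theorem [OS], every class in Theorem B has minimal genus
$$\binom{d-1}{2}-\sum\binom{m_i}{2}.$$
This covers all classes of nonnegative square with $m_i\le\varepsilon d$, and a range of negative classes. Adjunction forces $d^2\ge\sum m_i^2-\sum m_i$, so the second hypothesis is optimal up to the value of $c$.

For $k\ge4/\varepsilon^2$ and equal multiplicities $m$, the theorem applies whenever $d\ge(m-c/2)\sqrt k$. For comparison, algebraic curves with these multiplicities at very general points satisfy Nagata's inequality $d>m\sqrt k$ [OAI].

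For one family of manifolds we answer the second question completely. Let $\Sigma_h$ have genus $h$.

**Theorem C.** *There is a universal $h_0$ such that the speculation of [DLW] holds for every class and every symplectic form on $(\Sigma_h\times S^2)\#k\overline{\mathbb{CP}}^2$ whenever $h\ge h_0(k+1)$.*

Section 6 gives the explicit numerical criterion.

The surfaces $S_j$ have pairwise negative intersection numbers, and their genera are unbounded. So we settle neither the algebraic conjecture nor the symplectic question for a fixed genus.

**Method and credits.** We construct surfaces as multivalued sections over given surfaces, using the familiar correspondence between braid factorizations and curves [Ru, KK]. A handle of the base contributes a commutator to the factorization. We show that a bounded number of commutators can redistribute twisting among arbitrarily many sheets.

Lemma 2.1 refines the displacement trick of [BIP]. The cutting in Section 5 is in the spirit of Baader's scissor equivalence [Ba]. Joining sheets along a handle is a form of the circle sum and tilted transport discussed in [DLW]. A link between commutators and packing stability appears, for Hamiltonian diffeomorphisms, in Edtmair's work [Ed].

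We use two standard results.

* **Stability** [DLW, Theorem 1.3]. Suppose $b^+=1$ and $A$ is represented by an $\omega$-symplectic surface. Then it is represented by an $\omega'$-symplectic surface for every $\omega'$ deformation equivalent to $\omega$ with $\omega'(A)>0$.
* **Uniqueness** [LiLiu]. Any two symplectic forms on a rational or ruled manifold are deformation equivalent after a diffeomorphism.

## 2. Twists and commutators

The letter $C$ denotes universal constants, which may change from line to line.

Regard $B_a$ as the subgroup of the braid group $B_n$ on the first $a$ strands. Let $e$ denote exponent sum and $\operatorname{cl}$ commutator length. Let $\Delta_a\in B_a$ be the half twist and put $t_a=\Delta_a^2$. The $t_a$ commute with each other, $e(t_a)=a(a-1)$, and $t_0=t_1=1$. A prime on a braid denotes a conjugate, and $u\oplus v$ denotes braids placed side by side.

Write $u\ge v$ if $v^{-1}u$ is *quasipositive*, that is, a product of conjugates of $\sigma_1$. This order is invariant under left and right multiplication. Write $u\sim_h v$ if $v^{-1}u$ is a product of at most $h$ commutators. Such relations can be multiplied, with the indices adding, and $u'\sim_1u$.

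Replacing each strand by a block of $a$ strands that moves by translation embeds $B_a\wr B_l=B_a^l\rtimes B_l$ in $B_{la}$. Under this embedding, $\Delta_{la}=(\Delta_a,\dots,\Delta_a)\Delta_l$.

We use the *daisy relation* [EMV]. If $n=a_1+\dots+a_N$ with $a_i\ge0$ and $N\ge2$, then, for suitable conjugates in $B_n$,
$$t'_{n-a_1}\cdots t'_{n-a_N}=t_n^{N-2}\,(t_{a_1}\oplus\dots\oplus t_{a_N}).\tag{2.1}$$
This is the relation in a disc with $N$ holes, with the $i$-th hole filled by a disc containing $a_i$ marked points. The case $N=3$ is the lantern relation.

The first lemma lets us reuse commutators on a smaller scale.

**Lemma 2.1.** *Let $Z$ be a central subgroup of a group $G$. Suppose $v$ is a product of $h$ commutators in $Z\wr B_l$, and $u$ is a product of $lh$ commutators in $G$. Then $(u,1,\dots,1)v$ is a product of $h+1$ commutators in $G\wr B_l$.*

*Proof.* Append to $v$ the trivial commutator $[1,\gamma]$, where $\gamma\in B_l$ induces an $l$-cycle. This defines $\rho:\pi_1F\to Z\wr B_l$ with $\rho(\partial F)=v$, where $F$ has genus $h+1$ and one boundary component, which contains the base point. The associated $l$-fold cover $\tilde F$ is connected. It has Euler characteristic $-l(2h+1)$ and at most $l$ boundary components, so its genus exceeds $lh$.

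The boundary loop has $l$ lifts, which are paths. Choose an arc with both ends in the interior of the first lift that cuts off a subsurface of genus $lh$ containing no lifted base point. Take a flat $G$-bundle on $\tilde F$ which is trivialized outside this subsurface and has holonomy $u$ around its boundary.

For $\alpha\in\pi_1F$, let $f(\alpha)\in G^l$ list the holonomies along the $l$ lifts of $\alpha$. Then $f$ is a cocycle for the permutation action. Since $Z$ is central, conjugation by $\rho(\alpha)$ acts on $G^l$ by this same permutation. Hence $\alpha\mapsto f(\alpha)\rho(\alpha)$ is a homomorphism. Its value on $\partial F$ is $(u,1,\dots,1)v$. ∎

For a word $v=\prod_{a\le n} t_a^{k_a}$, put $|v|=\sum|k_a|\,a$.

**Proposition 2.2.** *If $e(v)=0$, then $\operatorname{cl}_{B_n}(v)\le C(1+|v|/n)$.*

*Proof.* In this proof we write products of the $t_a$ additively. Let $N=\lfloor\log_2n\rfloor$.

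*Step 1: lanterns.* Put
$$R(a,b)=t_{a+b}-t_a-t_b,\qquad L(a,b,c)=R(a,b+c)-R(a,b)-R(a,c).$$
Call $\pm L(a,b,c)$ a lantern of size $a+b+c$. By (2.1), it is a product of at most five commutators in $B_{a+b+c}$.

We claim that a sum of lanterns, each of size at most $n$ and with total size $S$, has commutator length $O(1+S/n)$ in $B_n$. Let $N_j$ count those with size in $(2^{j-1},2^j]$. Let $f_j$ be the commutator length in $B_{2^j}$ of the sum of those with size at most $2^j$. Lemma 2.1, with $l=2$ and trivial wreath element, gives
$$f_j\le5N_j+\tfrac12f_{j-1}+2.$$
Thus $f_N\le4+5\sum_{j\le N}N_j2^{j-N}=O(1+S/n)$. At most $2S/n$ lanterns have size greater than $2^N$. This proves the claim.

*Step 2: reduction to powers of two.* Write $\equiv$ for equality modulo lanterns of size at most $n$, and call their total size the cost. Modulo lanterns, $R$ is additive in each variable.

Let $p\ge4$ be a power of two, with $0\le r<p$ and $p+r\le n$. Write $r=jp/4+s$ with $0\le j\le3$ and $0\le s<p/4$. At cost $O(p)$,
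$$R(p,r)\equiv2R(p/2,r)\equiv jR(p/2,p/2)+R(p/2,2s).$$
Since $2s<p/2$, we can iterate, ending with $R(p,0)=0$ or $R(2,1)\equiv2R(1,1)$. So $R(p,r)$ is equivalent, at cost $O(p)$, to a combination of the $t_{2^i}$ of norm $O(p)$.

If $p$ is the largest power of two with $p\le a$, then $t_a=t_p+R(p,a-p)+t_{a-p}$. Iterating this identity as well, we obtain
$$v\equiv v_0=\sum_{j=0}^Nk_jt_{2^j}$$
at cost $O(|v|)$, with $|v_0|=O(|v|)$. By Step 1 it suffices to treat $v_0$.

*Step 3: powers of two.* Put $P(z)=\sum k_jz^j$. Since $t_1$ is trivial, we may change $k_0$ so that $P(2)=0$. We still have $S:=|v_0|=O(|v|)$. Since $e(v_0)=P(4)-P(2)=0$, there are integers $q_j$ with
$$P(z)=(z-2)(z-4)\sum_{j=0}^{N-2}q_jz^j .$$
The $i$-th Taylor coefficient of $1/((z-2)(z-4))$ lies in $[0,2^{-i}]$. Hence $|q_j|\le S2^{-j}$. We have
$$v_0=\sum q_j\rho_j,\qquad \rho_j=t_{4a}-6t_{2a}+8t_a\quad(a=2^j).$$

In $\langle t_a\rangle\wr B_4$ we have $t_{4a}=(t_a,t_a,t_a,t_a)\Delta_4^2$ and $t_{2a}=(t_a,t_a,1,1)\sigma_1^2$. So every $\rho_j$ is the image of one fixed element of $\mathbb Z\wr B_4$. Its class in the abelianization $\mathbb Z^2$ is $(4-12+8,\,12-12)=0$. It is therefore a product of a fixed number $K_0$ of commutators.

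Let $p_j=q_j\rho_j+q_{j-2}\rho_{j-2}+\cdots\in B_{2^{j+2}}$, trivial for $j<0$. We claim that
$$\operatorname{cl}(p_j)\le K_0S2^{-j}+3 .$$
Put $h=\lceil K_0S2^{-j}+3/4\rceil$. By induction, $p_{j-2}$ is a product of $4h$ commutators in $B_{2^j}$. Also $q_j\rho_j$ is a product of $h$ commutators in $\langle t_{2^j}\rangle\wr B_4$. Lemma 2.1 gives $\operatorname{cl}(p_j)\le h+1$, which proves the claim. Since $v_0=p_{N-2}+p_{N-3}$, the proposition follows. ∎

Define the *complexity* of $\beta\in B_n$ by
$$\kappa(\beta)=\min\Big\{h+|v|/n\ :\ \beta\sim_h t_n^jv,\quad j\in\mathbb Z,\quad v=\prod t_a^{k_a}\Big\},$$
with $\kappa=\infty$ if there is no such expression. It is subadditive and invariant under inversion. Conjugation changes it by at most $1$, and $\kappa(t_a)\le1$.

**Corollary 2.3.** *If $e(\beta)\ge0$ and $\kappa(\beta)<\infty$, then $\beta$ is a quasipositive braid times a product of at most $C(1+\kappa(\beta))$ commutators.*

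*Proof.* Assume $n\ge2$ and write $\beta\sim_ht_n^jv$. Let $j_0\le j$ be the least integer with $e(t_n^{j_0}v)\ge0$. Then $|j_0|\le1+|v|/n$. This exponent sum is even and less than $n(n-1)$. By Gauss's theorem on three triangular numbers, it equals $e(t_at_bt_c)$ for some $a,b,c\le n$. Proposition 2.2 applies to $t_n^{j_0}v(t_at_bt_c)^{-1}$, which has norm at most $2|v|+4n$. The remaining factor $t_n^{j-j_0}t_at_bt_c$ is positive. ∎

**Lemma 2.4.**
1. *For $0\le m_1,\dots,m_k\le n$, there are conjugates such that*
$$\kappa(t'_{m_1}\cdots t'_{m_k})\le C\Big(1+\frac1n\sum\min(m_i,n-m_i)\Big).$$
2. *Consider three consecutive blocks of sizes $2a,b,2a$. The braid that rotates the outer blocks by a half turn about the stationary middle block has complexity at most $C$.*

*Proof.* (1) We first show that $\kappa(t_{a_1}\oplus\dots\oplus t_{a_N})\le3$. After one conjugation, $a_1\ge a_2\ge\cdots$. Put $v_i=t_{a_i}\cdots t_{a_N}\in B_{a_i}$. Then
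$$t_{a_1}\oplus\dots\oplus t_{a_N}=(v_1\oplus\dots\oplus v_N)(v_2\oplus\dots\oplus v_N\oplus1)^{-1}.$$
The braid $v_2\oplus\dots\oplus v_N\oplus1$ is conjugate to $1\oplus v_2\oplus\dots\oplus v_N$. So the product is $\sim_1v_1$, and $|v_1|\le n$.

Leave the twists with $m_i\le n/2$ unconjugated. Divide the others into groups so that the deficits $n-m_i$ in each group sum to at most $n$, and to more than $n/2$ in all groups but one. Complete each group's deficits to a partition of $n$ by adding one part. By (2.1), suitable conjugates of the twists in that group have a product of complexity at most $3+2$. Summing proves (1).

(2) Apply $\sigma_1\sigma_2\sigma_1=\sigma_1^2\cdot\sigma_1^{-1}\sigma_2\sigma_1$ to the three blocks. This writes our braid as $t_{2a+b}(t_{2a}\oplus t_b)^{-1}$ times a conjugate of $\Delta_{4a}$. The braid $\Delta_{4a}t_{2a}^{-3}t_a^4\in\langle\Delta_a\rangle\wr B_4$ is the image of a fixed element of $\mathbb Z\wr B_4$, with abelianization $(4-12+8,\,6-6)=0$. Hence $\kappa(\Delta_{4a})\le C$. ∎

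## 3. From braids to symplectic surfaces

Let $D=\bigcup D_i$ be a finite union of symplectic surfaces meeting in transverse positive double points, called nodes. Fix integers $n_i\ge1$.

A *local model* at a node $\nu\in D_i\cap D_j$ is a reduced holomorphic curve in the closed bidisc $|z|,|w|\le1$. Here $D_i$ corresponds to $w=0$ and $D_j$ to $z=0$. We require the curve to avoid the torus $|z|=|w|=1$. Near $|z|=1$ it must be an unbranched $n_i$-sheeted graph over the $z$-axis, and near $|w|=1$ an unbranched $n_j$-sheeted graph over the $w$-axis. Traversing the two circles counterclockwise gives braids $\beta_{i,\nu}$ and $\beta_{j,\nu}$.

**Lemma 3.1.** *Suppose every node has a local model, and for each $i$ there is an identity in $B_{n_i}$ of the form*
$$t_{n_i}^{\,D_i\cdot D_i}=\prod_\nu\beta'_{i,\nu}\cdot\prod_a t'_{m_a}\cdot\prod\sigma_1'\cdot\prod_{j=1}^{g(D_i)}[\alpha_j,\gamma_j].\tag{3.1}$$
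*Then every neighbourhood of $D$ contains a possibly reducible symplectic curve of class $\sum n_i[D_i]$ with this braid monodromy. Its only singularities are those of the local models and one ordinary $m_a$-fold point for each factor $t'_{m_a}$.*

The components of the curve can be read off from the local models and the permutations in (3.1), including those of the conjugating braids. A small blow-up at an $m_a$-fold point resolves it and subtracts $m_aE$ from the class.

*Proof.* After a small isotopy the $D_i$ meet $\omega$-orthogonally [Go, Lemma 2.3], so they are the axes of a Darboux chart at each node. On $D_i$ choose a further point for each factor $t'_m$ or $\sigma_1'$, and a Darboux chart there with $D_i=\{w=0\}$. Choose a tubular neighbourhood of $D_i$ whose fibre coordinate in these charts is $w$. Over a small disc at each further point, take $w^m=z^m$ or $w^2=z$ respectively, together with constant sheets.

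The space of $n$-point subsets of $\mathbb C$ is a $K(B_n,1)$. The normal bundle of $D_i$ is trivial outside one more disc, and its clutching braid is the left side of (3.1). So (3.1) says that these models, together with the loops $\beta_{i,\nu}$ around the nodes, extend over the rest of $D_i$ to a smooth $n_i$-valued section with distinct values. Near each node we take it independent of $|z|$.

Multiply this section by a small $\lambda>0$. Over the chosen discs it stays holomorphic. Elsewhere, outside fixed discs about the nodes, its sheets converge to $D_i$ in $C^1$ as $\lambda\to0$. It is therefore symplectic there.

It remains to insert the local models. Near $|z|=1$, replace each sheet $w=f(re^{i\phi})$ by $w=f(\chi(r)e^{i\phi})$, where $\chi$ is nondecreasing, initially equal to $r$, and eventually constant. The area form of the $w$-plane pulls back nonnegatively, so the sheet stays symplectic. It then extends to all larger $|z|$, independently of $|z|$. Do the same at the other end, and scale both coordinates by $\lambda$. The two ends are disjoint and match the scaled sections. ∎

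## 4. Unbounded negativity

**Theorem 4.1.** *Let $D_1,D_2$ be symplectic surfaces of positive genus meeting transversely and positively in $p\ge1$ points, with $D_1^2=D_2^2=-p$. Put $P=[D_1]+[D_2]$. For each $j\ge1$, every neighbourhood of $D_1\cup D_2$ contains a symplectic surface $S_j$ with*
$$[S_j]=\nu_jP+j[D_1],\qquad j^2\le\nu_j\le C_p\,j^2,$$
*where $C_p$ depends only on $p$. In particular, $S_j^2=-pj^2$ and $S_j$ has genus $O(j^2)$.*

*Proof. Step 1: raising the genera.* Fix $N$. At every node use the model consisting of both axes, labelled $0$, and $2N$ annuli $zw=c_i$, labelled $1,\dots,2N$. Both boundary braids equal $t_{2N+1}^{-1}$. So (3.1) holds with no conjugations and with a commutator $[1,\gamma]$, for any $\gamma$.

Over $D_1$, choose $\gamma$ to permute the labels $\{0,1,\dots,N\}$ cyclically and fix the rest. Over $D_2$, do the same with $\{0,N+1,\dots,2N\}$. Lemma 3.1 gives two surfaces, of classes $[D_1]+NP$ and $[D_2]+NP$, meeting only at the $p$ nodes. Both have square $-p$. Each contains $N$ disjoint punctured copies of a surface of positive genus.

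We may therefore assume that both genera exceed any given constant depending on $p$. This replacement preserves the form of the conclusion.

*Step 2: a smooth local model.* Put
$$m=5j^2,\qquad a=7j^2-j,\qquad b=2j^2,$$
and let $s\ge0$ be an integer to be chosen. At every node take the following curves. The last two columns give the number of boundary strands of one such curve, and the number of turns they make about the origin.

| Curve | Copies | Over $D_1$ | Over $D_2$ |
|---|---|---|---|
| $w=c$ | $m$ | 1 strand, $0$ turns | none |
| $z^2w=c$ | $a$ | 1 strand, $-2$ turns | 2 strands, $-\frac12$ turn |
| $zw=c$ | $s$ | 1 strand, $-1$ turn | 1 strand, $-1$ turn |
| $zw^2=c$ | $b$ | 2 strands, $-\frac12$ turn | 1 strand, $-2$ turns |

Choose the constants in $(0,1)$, increasing in the order listed, with $c_i<c_{i+1}^2$. On an annulus with constant $c$ we have $c\le|zw|\le\sqrt c$, and on a disc $|zw|\le c$. So the curves are disjoint, and on both sides the boundary strands are nested in the order listed. The numbers of strands are
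$$n_1=m+a+s+2b,\qquad n_2=2a+s+b,\qquad n_1-n_2=j.$$

Let $\beta_1,\beta_2$ be the boundary braids and put $u_i=\beta_i^{-1}t_{n_i}^{-1}$. The braid $u_1$ rotates the four groups of strands by $-1,1,0,-\frac12$ turns. The braid $u_2$ rotates its three groups by $-\frac12,0,1$ turns.

A full turn of $r$ points around $r_0$ stationary inner points is conjugate to $t_{r_0+r}t_{r_0}^{-1}$. The half turns are covered by Lemma 2.4(2), because $a$ and $b$ are even. Hence
$$\kappa(u_i)\le C,$$
independently of $j$ and $s$.

Rotating $r$ points by $\phi$ turns around $r_0$ inner points contributes $\phi\, r(r-1+2r_0)$ to the exponent sum. Therefore
$$\begin{aligned}
e(u_1)&=-m(m-1)+a(a-1+2m)-b\big(2b-1+2(m+a+s)\big),\\
e(u_2)&=-a(2a-1)+b\big(b-1+2(2a+s)\big).
\end{aligned}$$
Adding gives
$$e(u_1)+e(u_2)=m-(m-a+b)^2=4j^2=2b.$$
Since $a\ge3b$, we have $e(u_2)<0$ when $s=0$. Each increment of $s$ raises $e(u_2)$ by $2b$. Choose the least $s$ with $e(u_2)\ge0$. Then $e(u_1)\ge0$ as well, and $s\le a^2/b+1=O(j^2)$.

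*Step 3: closing up.* By Corollary 2.3,
$$t_{n_i}^{-p}=\beta_i^pu_i^p=\beta_i^p\cdot(\text{a quasipositive braid})\cdot(\text{at most }Cp\text{ commutators}).$$
By Step 1, the $D_i$ have enough handles for these commutators and one more. On the extra handle put $[1,\gamma]$, where $\gamma$ induces an $n_i$-cycle.

Lemma 3.1 now gives a smooth symplectic curve. Its part over each $D_i$ is connected, and the annuli join these two parts. Its class is $n_2P+j[D_1]$, with $j^2\le n_2=O(j^2)$. The square follows from $P\cdot D_i=0$, and the genus bound follows from adjunction. ∎

The next lemma produces the required pair in small manifolds.

**Lemma 4.2.** *Let $D,E,\tilde E$ be symplectic surfaces of square $-1$. Suppose each two meet transversely and positively in one point, and these three points are distinct. If $D$ has positive genus, then the hypotheses of Theorem 4.1 hold, with $p=1$, for surfaces in the classes $E+2D$ and $\tilde E+2D$.*

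*Proof.* Use four sheets over $D$ and one over each of $E,\tilde E$. At $E\cap\tilde E$ keep the node. At each node on $D$, use three discs $w=c_i$ and one annulus $zw=c$, with $c_i\ll c$. The boundary braid over $D$ is $\beta=t_3t_4^{-1}$, and the annulus is attached to strand $4$.

The lantern relation gives $t_3\sigma_3t_3\sigma_3=t_4\sigma_1^2$. The braid $X=\sigma_2\sigma_1\sigma_3\sigma_2$ conjugates $\sigma_1$ to $\sigma_3$. Hence
$$t_4^{-1}=\beta\cdot(\sigma_3\beta\sigma_3^{-1})\cdot X\sigma_1^2X^{-1}\sigma_1^{-2},$$
which has the form (3.1).

The permutation of $X$ is $(13)(24)$, and the two annuli are attached to strands $4$ and $3$. So Lemma 3.1 gives two surfaces, in the stated classes, meeting only at the retained node. Each has square $-1$. Each contains a double cover of a punctured copy of $D$, so has positive genus. ∎

### Proof of Theorem A

**(1), failure.** Blow up ten general points $p_1,\dots,p_{10}$ of a smooth plane cubic. Let $D$ be the proper transform of the cubic, $E$ the exceptional curve over $p_1$, and $\tilde E$ the proper transform of the line $p_1p_2$. These satisfy the hypotheses of Lemma 4.2.

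For the irrational ruled case, let $L$ be a line bundle of order two over a curve of positive genus. The square roots of $1\in L^{\otimes2}$ form a connected unbranched bisection of $\mathbb P(\mathcal O\oplus L)$, of square zero. Blow up one of its points. Take $D$ to be its proper transform, and $E,\tilde E$ to be the components of the singular fibre. Lemma 4.2 applies again.

Further blow-ups can be made away from these curves. So every manifold in question has a Kähler form for which Theorem 4.1 gives surfaces $S_j$.

Now let $\omega$ be any symplectic form. By uniqueness, we may assume it is deformation equivalent to this Kähler form. Since $b^+=1$, the nonzero class $P$ of square zero is never orthogonal to a symplectic class. Its area therefore stays positive along the deformation. As $\nu_j\ge j^2$, we get $\omega(S_j)>0$ for large $j$. Stability gives $\omega$-symplectic surfaces in these classes.

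**(1), boundedness.** Suppose $M$ is rational with $K^2\ge0$. Then $K\cdot[\omega]<0$. By Taubes' theorem and the wall-crossing formula [Ta, LiLiu], the class $-K$ is represented by a $J$-holomorphic cycle for every compatible $J$.

Let $S$ be a symplectic surface with $S^2\le-3$, and choose $J$ making it holomorphic. Adjunction gives $-K\cdot S<0$, so $S$ is a component of this cycle. Thus $0<\omega(S)\le-K\cdot[\omega]$. The class $v=2[S]+K$ then has bounded pairing with $[\omega]$, and $v^2\ge K^2-8$ by adjunction. Since $[\omega]^\perp$ is negative definite, there are only finitely many such classes.

Next let $M$ be an $S^2$-bundle over $\Sigma_h$ with $h\ge1$. Choose a rational basis $T,F$, where $F$ is the fibre, $T^2=0$ and $T\cdot F=1$. If $[S]=xT+yF$, then
$$2g(S)-2=x(2h-2)+2y(x-1).$$
For $x\ne0$, Kneser's inequality for the projection to the base gives $2g(S)-2\ge|x|(2h-2)$. Hence $y(x-1)\ge0$. So $S^2=2xy<0$ forces $x=1$, and then $\omega(S)>0$ bounds $y$ below.

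**(2).** Degrees $d\le3$ are covered by (1). For $d=4$, adjunction gives $S^2\ge-2$.

For $d\ge5$, all smooth surfaces of degree $d$ are symplectomorphic by Moser's theorem, so one example suffices. Take
$$x_0x_1f=QG,$$
where $Q$ is a general quadric and $f,G$ are general of degree $d-2$. By Bertini's theorem this surface is smooth away from the curves $\{x_0=G=0\}$ and $\{x_1=G=0\}$. Along them, the differential $f\,d(x_0x_1)-Q\,dG$ is nonzero for general $f,Q$.

These two plane curves have degree $d-2\ge3$ and meet transversely in $d-2$ points. By adjunction each has square $-(d-2)$. Apply Theorem 4.1.

**(3).** By [Don], $M$ contains a symplectic surface of positive genus and square $q>0$. Lemma 3.1, applied to the identity $t_2^q=t_2\cdots t_2$, gives two copies of it meeting positively in $q$ points. Blow up $q-1$ of these points, and two further points on each copy. Apply Theorem 4.1 with $p=1$. ∎

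## 5. Proof of Theorem B

The surface $\Sigma$ may have no handles. We first show that a full twist itself supplies many commutators.

**Lemma 5.1.** *Let $X\in B_{2a}$ be the positive crossing of two blocks of size $a$. Then $X\ge u\oplus v$ whenever $u,v\in B_a$ and $uv=t_a$.*

*Proof.* Consider the smooth curve $\prod_{i=1}^a(w^2-z-c_i)=0$, with small distinct real $c_i$. It has $a$ simple branch points over the unit disc, so its boundary braid is quasipositive. On $|z|=1$ its roots are approximately $\pm(\sqrt z+c_i/(2\sqrt z))$. The two blocks are exchanged positively while each rotates by $-\pi$. So the boundary braid is $X(\Delta_a^{-1}\oplus\Delta_a^{-1})$. Conjugating by $u\Delta_a^{-1}\oplus1$ gives $X(u\oplus v)^{-1}$. ∎

**Lemma 5.2.** *Let $b=lx+r$, with $0\le r<x$ and $l$ larger than a universal constant. There is $s\in B_x$ with*
$$\kappa(s)\le Cl,\qquad e(s)\ge b^2-b^2/x-3b,$$
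*such that $t_b\ge s\gamma$ in $B_b$ for every product $\gamma$ of at most $\lceil l^2/10\rceil$ commutators in $B_x$.*

*Proof.* Divide the strands into $l$ blocks of size $x$ and a last block of size $r$. Then $t_b=t_{lx}\,Y\,(1\oplus t_r)$, where $Y$ takes the last block across all the others and back.

Split each passage across an $x$-block into a crossing with its rightmost $r$ strands and a crossing with its other $x-r$ strands. The second crossing takes place within the positions of that $x$-block. By Lemma 5.1, we may decrease the braid by replacing each of the $2l$ crossings of the first kind by $t_r\oplus1$. For the very last one, use $t_r^2\oplus t_r^{-1}$ instead, which cancels the factor $1\oplus t_r$. This gives
$$t_b\ge t_{lx}\,(v_1,\dots,v_l),$$
where each $v_i\in B_x$ is a product of a bounded number of conjugates of twists and their inverses. Writing $X_i$ for the block crossings, the right side equals
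$$(v_1t_x,\dots,v_lt_x)\,(X_{l-1}\cdots X_1)^l .$$

By Lemma 5.1, each $X_i$ may be replaced by $(t_xv^{-1},v)$ in slots $i,i+1$, for any $v\in B_x$. Recall that $t_x$ is central in $B_x$. Group the first $l-1$ copies of $X_{l-1}\cdots X_1$ into consecutive triples. In each triple, and for each odd $i$, use successively $v=\alpha,\ \beta,\ \alpha^{-1}\beta^{-1}$. Use $v=1$ everywhere else in these copies. Up to powers of $t_x$, each such choice contributes $1$ to slot $i$ and an arbitrary commutator to slot $i+1$. We obtain $\lfloor l/2\rfloor\lfloor(l-1)/3\rfloor\ge\lceil l^2/10\rceil$ arbitrary commutators.

Use the last copy to collect all slots into the first, again by Lemma 5.1:
$$(g_1,\dots,g_l)X_{l-1}\cdots X_1\ \ge\ (t_x^{l-1}g_1\cdots g_l,\,1,\dots,1).$$
Conjugates of commutators are commutators, so this proves the required inequality with $s=t_x^{l^2}v_1\cdots v_l$. Clearly $\kappa(s)\le Cl$.

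Each replacement of a crossing of $a$-blocks lowers the exponent sum by $a$. Hence
$$e(s)=b(b-1)-2lr-l(l-1)x=b^2-l^2x-(2l+1)r\ge b^2-b^2/x-3b.\qquad∎$$

Say that $t_b^q$ *dominates* a list $(m_i)$ if $t_b^q\ge\prod t'_{m_i}$ for some conjugates in $B_b$. The order of the list is irrelevant. Domination is preserved when an entry $m$ is replaced by a list dominated by $t_m$.

**Proposition 5.3.** *There are universal constants $\theta\in(0,1/100)$ and $L\ge4/\theta$, with $L$ an integer, such that the following holds. Let $q\ge1$ and $b\ge L\mu$ be integers, where $\mu\ge1/\theta$ is real. Suppose that:*

* *every $m_i$ is at most $(1+\theta)\mu$;*
* *the entries smaller than $\mu$ have sum at most $\theta qb^2/\mu$;*
* *$\sum m_i^2\le qb^2(1+\theta/\mu)$.*

*Then $t_b^q$ dominates $(m_i)$.*

*Proof.* Put $x=\lceil(1+5\theta)\mu\rceil\le(1+6\theta)\mu$ and $l=\lfloor b/x\rfloor$. Take $s$ from Lemma 5.2.

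At most $2qb^2/\mu^2$ entries are at least $\mu$, and each of these has $x-m_i\le6\theta\mu$. So, for large $L$,
$$\sum\min(m_i,x-m_i)\le13\theta qb^2/\mu\le26\theta ql^2x.$$
By Lemma 2.4(1), there is a product $\tau=\prod t'_{m_i}$ in $B_x$ with
$$\kappa(\tau^{-1}s^q)\le Cq(l+\theta l^2).$$

Next compare exponent sums. Since $m_i\le(1+\theta)\mu$,
$$e(\tau)\le\Big(1-\frac1{(1+\theta)\mu}\Big)\sum m_i^2\le qb^2\Big(1-\frac{1-2\theta}{\mu}\Big).$$
On the other hand,
$$e(s^q)\ge qb^2\Big(1-\frac{1-4\theta}{\mu}-\frac3{L\mu}\Big)\ge e(\tau).$$

Choose $\theta$ small and then $L$ large. Corollary 2.3 then gives $s^q\gamma\ge\tau$ for a product $\gamma$ of at most $ql^2/10$ commutators in $B_x$. Applying Lemma 5.2 to each of the $q$ factors gives $t_b^q\ge s^q\gamma\ge\tau$. ∎

**Merging.** Put $k_0=4L^2$. Take at least $k_0$ integers in an interval $[\mu,(1+\theta)\mu]$ with $\mu\ge1/\theta$. Let $P$ be their sum and $V$ their sum of squares, and set
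$$b=\big\lceil\sqrt{V/(1+\theta/\mu)}\,\big\rceil .$$
Since $\sqrt V\ge2L\mu$, Proposition 5.3 shows that $t_b$ dominates them. Also
$$b^2\le V-0.9\,\theta V/\mu+3\sqrt V\le V-\theta V/(2\mu).$$
As $V/\mu\ge P$, we obtain
$$\frac V{1+\theta}\le b^2\le V-\frac\theta2P.\tag{5.1}$$
We call replacing these entries by $b$ a *merge*. To dominate a list, it suffices to dominate any list obtained from it by merges.

*Proof of Theorem B.* Put $q=\Sigma^2$, $N=\lceil1/\theta\rceil$, $c=\theta/(2N)$ and $u=\varepsilon Nd$, with $\varepsilon$ to be chosen. Note that $u\ge N\max m_i\ge N$. We change the list in three stages.

*Stage 1: very small entries.* Whenever $N^2$ entries equal the same $m<N$, replace them by the single entry $Nm$. This is allowed, since deleting the letters $\sigma_m,\sigma_{2m},\dots$ from $t_{Nm}=(\sigma_1\cdots\sigma_{Nm-1})^{Nm}$ leaves $N^2$ conjugates of $t_m$. The sum of squares is unchanged. Afterwards every entry is at most $u$, and the sum of the list is at least $\frac1N\sum m_i$.

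*Stage 2: entries up to scale $u$.* Divide $[N,\infty)$ into bins $[N(1+\theta)^i,N(1+\theta)^{i+1})$. As long as a bin with lower endpoint at most $u$ contains $k_0$ entries, merge $k_0$ of them. This terminates because the list gets shorter. Every entry is now at most $2\sqrt{k_0}\,u$.

*Stage 3: a common size.* Put $\mu=Ru$, where $R$ is a universal constant with $4k_0/R^2\le\min(\theta,1/k_0)$. In each bin with lower endpoint above $u$, repeatedly select groups whose sum of squares lies in $[(1+\theta)\mu^2,(1+2\theta)\mu^2]$. Stop when the unselected entries of that bin have sum of squares below $(1+\theta)\mu^2$. The choice of $R$ makes this possible and ensures that each group has at least $k_0$ entries. Merge each group. By (5.1), the new entries lie in $[\mu,(1+\theta)\mu]$.

Call the entries not created in Stage 3 *leftovers*. They are at most $\mu$, and their sum is at most $C_1u$ for a universal $C_1$. Indeed, there are boundedly many below $N$. Each bin from Stage 2 contains fewer than $k_0$, and these contribute a geometric series. There are boundedly many other occupied bins, and each contributes at most $(1+\theta)\mu^2/u$.

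Every entry present after Stage 1 is either merged or a leftover. So by (5.1) and the hypothesis, the final sum of squares is at most
$$\sum m_i^2-\frac\theta2\Big(\frac1N\sum m_i-C_1u\Big)\le qd^2+C_1u.$$

Take $b=d-1$. We have $d\ge1/\varepsilon$ and $\mu=\varepsilon RNd$. So, for a sufficiently small universal $\varepsilon$,
$$b\ge L\mu,\qquad 2qd+C_1u\le\theta qb^2/\mu .$$
Proposition 5.3 now applies to the final list. Hence $t_{d-1}^q$ dominates the original list.

Finally,
$$t_d^q=t_{d-1}^q\,(\sigma_{d-1}\cdots\sigma_1\sigma_1\cdots\sigma_{d-1})^q .$$
This gives a factorization (3.1) over $\Sigma$, with trivial commutators, whose half twists act transitively on the $d$ sheets. Apply Lemma 3.1 and blow up the $k$ multiple points. The result is a connected embedded symplectic surface in the required class. ∎

When $b^+(M)=1$, stability extends the conclusion to every deformation equivalent form that is positive on the class.

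## 6. Proof of Theorem C

By uniqueness, we may assume that $\omega$ is deformation equivalent to a blow-up of a product form. Let $T=[\Sigma_h]$ and $F=[S^2]$. For $A=xT+yF-\sum m_iE_i$, we have
$$2g(A)-2=x(2h-2)+\rho,\qquad \rho=2y(x-1)-\sum m_i(m_i-1).$$

**Proposition 6.1.** *Let $h\ge h_0(k+1)$. If*
$$x\ge1,\qquad 0\le m_i\le x,\qquad \rho\ge0,\tag{6.1}$$
*then $A$ is represented by a symplectic surface for some form in this deformation class. By stability, it is so represented for every such form with $\omega(A)>0$.*

*Proof.* Write $y=qx+r$ with $0\le r<x$. The graph of a degree $q$ map $\Sigma_h\to S^2$ has square $2q$. It is symplectic for a product form with large base area. Take $x$ sheets over this graph and one sheet over each of $r$ fibres. At each node use $x-1$ discs and one annulus, as in Lemma 4.2. The boundary braid over the graph is $t_{x-1}t_x^{-1}$.

By Lemma 2.4(1), the conjugates can be chosen so that
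$$\Big(\prod_{j=1}^r t'_{x-1}t_x^{-1}\cdot\prod_i t'_{m_i}\Big)^{-1}t_x^{2q}$$
has complexity at most $C(k+1)$. Its exponent sum is $\rho\ge0$. Corollary 2.3 gives an identity (3.1) using at most $C(k+1)$ handles. One more handle makes the monodromy transitive. Apply Lemma 3.1 and blow up. ∎

The conditions in the speculation are necessary, by positivity of area and adjunction. Conversely, suppose that $\omega(A)>0$ and that $A$ has a smooth representative of genus $g(A)$. If $x\ne0$, Kneser's inequality gives $\rho\ge0$.

*Case $x\ge1$.* Suppose some $m_i\notin[0,x]$. Then $A\cdot E<0$ for $E=E_i$ or $E=F-E_i$. The reflection $A\mapsto A+2(A\cdot E)E$ is induced by a diffeomorphism. It preserves $x$, strictly increases $g(A)$ and $\rho$, and strictly decreases $|m_i-x/2|$.

After finitely many reflections we reach a class satisfying (6.1). It has a symplectic representative by Proposition 6.1, and a smooth representative of smaller genus. This contradicts [OS]. So $A$ itself satisfies (6.1), and Proposition 6.1 applies.

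*Case $x\le0$.* Put $n=-x$. Scale $\omega$ so that its Poincaré dual is $T+aF-\sum\tau_iE_i$. Then $0<\tau_i<1$, because $E_i$ and $F-E_i$ are exceptional classes, and $2a>\sum\tau_i^2$. From $\omega(A)>0$ we get $2y>\sum(2\tau_im_i+n\tau_i^2)$. Therefore
$$\rho<-\sum f(m_i,\tau_i),\qquad f(m,\tau)=m(m-1)+2(n+1)m\tau+n(n+1)\tau^2.$$

For integers $m$ and $\tau\in[0,1]$ we have $f\ge0$:

* For $m\ge0$ this is clear.
* For $-n\le m<0$, the minimum over real $\tau$ is $|m|(1-|m|/n)\ge0$.
* For $m<-n$, the function decreases on $[0,1]$, and $f(m,1)=(m+n)(m+n+1)\ge0$.

So $\rho<0$. This forces $x=0$ and $g(A)=0$, which is the case of spheres proved in [DLW, Theorem 1.9]. ∎

In particular, a class with $x\neq0$ in these manifolds is represented by a symplectic surface if and only if it has positive area and satisfies (6.1).

## References

[Ba] S. Baader, *Scissor equivalence for torus links*, arXiv:1011.0876.

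[B+] T. Bauer, B. Harbourne, A. L. Knutsen, A. Küronya, S. Müller-Stach, X. Roulleau, T. Szemberg, *Negative curves on algebraic surfaces*, Duke Math. J. 162 (2013).

[Bi] P. Biran, *A stability property of symplectic packing*, Invent. Math. 136 (1999).

[BIP] D. Burago, S. Ivanov, L. Polterovich, *Conjugation-invariant norms on groups of geometric origin*, Adv. Stud. Pure Math. 52 (2008).

[DL] J. G. Dorfmeister, T.-J. Li, *The minimal genus problem*, arXiv:2303.03257.

[DLW] J. G. Dorfmeister, T.-J. Li, W. Wu, *Stability and existence of surfaces in symplectic 4-manifolds with $b^+=1$*, arXiv:1407.1089.

[Don] S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996).

[Dor] J. G. Dorfmeister, *Bounded negativity and symplectic 4-manifolds*, arXiv:1601.01202, version of January 2016.

[Ed] O. Edtmair, *Packing stability and the subleading asymptotics of symplectic Weyl laws*, preprint, 2025.

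[EMV] H. Endo, T. Mark, J. Van Horn-Morris, *Monodromy substitutions and rational blowdowns*, J. Topol. 4 (2011).

[Go] R. Gompf, *A new construction of symplectic manifolds*, Ann. of Math. 142 (1995).

[KK] V. Kharlamov, Vik. Kulikov, *On braid monodromy factorizations*, Izv. Math. 67 (2003).

[LL] B.-H. Li, T.-J. Li, *Symplectic genus, minimal genus and diffeomorphisms*, Asian J. Math. 6 (2002).

[LiLiu] T.-J. Li, A.-K. Liu, *Symplectic structure on ruled surfaces and a generalized adjunction formula*, Math. Res. Lett. 2 (1995); and *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[OAI] OpenAI, *Nagata's conjecture for plane curves*, preprint, 2026. See also J. Tevelev, arXiv:2610.30050.

[OS] P. Ozsváth, Z. Szabó, *The symplectic Thom conjecture*, Ann. of Math. 151 (2000).

[Ru] L. Rudolph, *Algebraic functions and closed braids*, Topology 22 (1983).

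[Ta] C. H. Taubes, *SW ⇒ Gr: from the Seiberg–Witten equations to pseudo-holomorphic curves*, J. Amer. Math. Soc. 9 (1996).
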